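# Kummer varieties of non-crystallographic reflection groups

Claude

*Autonomous unpublished manuscript*

## Introduction

A *symplectic variety* will mean a normal complex variety with rational Gorenstein singularities and a closed non-degenerate 2-form on its regular locus. A projective one is *primitive* if $H^1(\mathcal O)=0$ and the 2-form is unique up to a scalar. It is *irreducible* if the 2-form generates the algebra of reflexive forms on every connected quasi-étale cover. The irreducible ones are the hyperkähler factors in the singular Bogomolov decomposition [H-P].

Namikawa [Na 1] proposed to find new examples by deforming singular ones. The oldest source of singular ones is Kummer's construction, the quotient of a torus by a finite group $G\subset Sp(V)$ (cf. [Fu], [A-W]). It is subject to a crystallographic restriction: if $G$ acts on a complex torus with tangent space $V$, then $V\oplus\bar V\cong V\oplus V$ has rational character. This excludes, for instance, the Coxeter groups $H_3$ and $H_4$.

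We shall show that these groups have compact complex Kummer varieties nevertheless. The quotient exists in characteristic $p$, and we deform it to characteristic zero.

Let $F$ be a real quadratic field and $D$ the quaternion algebra over $F$ ramified exactly at the real places. Let $G\subset GL_n(D)$ be a finite irreducible group with irrational character. Assume that $-1\in G$ and that all symplectic reflections in $G$ have order 2. If $p$ is a large prime inert in $F$, then $G$ acts symplectically on a supersingular abelian variety $A$ of dimension $2n$ over $k=\bar{\mathbf F}_p$ (Lemma (1.3)). The pair $(A,G)$ has no algebraic lifting. Put $W=W(k)$.

**Theorem (2.4).** *The quotient $A/G$ has a projective lifting to characteristic zero if and only if $G$ contains a reflection. In that case it lifts over $W$, and the geometric generic fibre of any projective lifting is a primitive symplectic variety.*

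For the reflection groups of icosahedral type we can say much more.

**Theorem (3.5).** *Let $G$ be one of the groups*

| $G$ | $G_{22}$ | $H_3$ | $G_{27}$ | $2\cdot J_2$ | $H_4$ | $G_T$ |
|---|---|---|---|---|---|---|
| $2n$ | 4 | 6 | 6 | 6 | 8 | 8 |

*For every large prime $p\equiv\pm2 \pmod 5$ there is a complex projective variety $X$ of dimension $2n$, with reduction $A/G$, which has the following properties.*

1. *$X$ is an irreducible symplectic variety with $\mathbf Q$-factorial terminal singularities and $b_2(X)=3$. Its regular locus has no non-trivial finite étale cover.*
2. *Every singularity of the generic Calogero–Moser variety of $G$ occurs on $X$, in the sense of (3.2).*
3. *$X$ is not deformation equivalent to a $\mathbf Q$-factorial terminalization of $M/\Gamma$, for any compact Kähler symplectic manifold $M$ and any finite group $\Gamma$ of symplectic automorphisms.*

Here $J_2$ is the Hall–Janko group and $G_T$ is Cohen's quaternionic reflection group of type $T$. By the tables of [S-T] and [Co], the last five groups are all the primitive real, complex or quaternionic reflection groups of rank $\ge3$ that violate the crystallographic restriction. So every primitive reflection group of rank $\geq 3$ now has a compact Kummer variety.

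By (3), the new varieties lie outside the quotient constructions from tori, K3 surfaces and hyperkähler manifolds. Since $b_2=3$, no deformation of them has a Lagrangian fibration. They are singular, so we do not obtain a new symplectic *manifold*. We also do not decide whether their deformation types depend on $p$, or whether they are pairwise distinct.

The case of surfaces is classical. Katsura [Kat] found groups which give Kummer K3 surfaces only in characteristic $p$, and K3 surfaces lift by Deligne [De]. No new deformation type can arise there. In dimension four, Fu and Menet [F-M] have examples with $b_2=3$ which are quotients of manifolds. Donten-Bury, Kapustka, Piroddi and Wawak [DKPW] have a terminalized quotient with $b_2=4$ carrying the Calogero–Moser singularity of the dihedral group of order 10. Non-algebraic equivariant liftings of abelian varieties were used by Petrov [Pe] for another purpose. The quasicrystalline orbifolds of [HMV] are a physical analogue of our quotients.

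Here is an outline of the proofs. Locally trivial deformations cannot give a projective lifting, because the only locally trivial lifting of $A/G$ is the quotient of a non-algebraic formal abelian scheme. We must smooth the $A_1$ singularities.

Following an idea of Etingof and Ginzburg [E-G], [Et], we deform the sheaf of algebras $\mathcal O_A\rtimes G$. Its obstruction groups vanish because $-1\in G$. A dimension count modelled on [Na 1, Theorem (2.2)] then shows that $\mathrm{Def}(A/G)$ is smooth over $W$.

The main point is to lift an ample line bundle. Its pull-back to $A$ has a connection whose curvature is a non-zero multiple of the symplectic form. A residue computation along the fixed loci shows that the line bundle is obstructed, to first order, in a smoothing direction. The single equation for extending it therefore has a linear term, and can be solved over $W$. Finally, we study the lifting by joining it to the non-algebraic one through a $p$-adic disc.

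## 1. Supersingular abelian varieties with a group action

**(1.1)** Let $F$ and $D$ be as above, and let $G\subset GL_n(D)$, $n\ge2$, be a finite group. The two real places of $F$ give complex symplectic representations $V_1,V_2$ of $G$ of dimension $2n$. Their characters take values in $F$ and are conjugate. A *reflection* is an element whose fixed space in $V_1$ has codimension 2. We consider three conditions.

(a) $\dim(\wedge^2V_1)^G=1$, and the character of $V_1$ is not rational.

(b) $-1\in G$, and every reflection in $G$ has order 2.

(c) The reflections form one conjugacy class and generate $G$, and some product of two reflections has order 3.

*We always assume (a) and (b).* By (a), $V_i$ has no proper non-zero $G$-stable symplectic subspace. Thus it is either irreducible or the sum of a non-symplectic irreducible representation and its dual. In both cases it is determined by any one of its constituents. Since $V_1\not\cong V_2$, we have
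$$(V_1\otimes V_2)^G=0 .$$

**Examples (1.2).** Let $F=\mathbf Q(\sqrt5)$, so that $D$ is the icosian algebra. The following groups satisfy (a), (b) and (c).

**(i)** The Coxeter groups $H_3$ and $H_4$. They lie in $GL_n(F)$, and $V_1=\mathfrak h\oplus\mathfrak h$ for the reflection representation $\mathfrak h$.

**(ii)** The Shephard–Todd groups $G_{22}$ and $G_{27}$. They are defined over $F(\sqrt{-1})$ and $F(\sqrt{-3})$, and both fields embed in $D$. Here $V_1=\mathfrak h\oplus\mathfrak h^*$.

**(iii)** The group $2\cdot J_2\subset GL_3(D)$, with its 315 reflections [Co], [Ti].

**(iv)** The group $G_T$ of [Co]. It is the image of $SL_2(5)\wr S_3$ acting on $(\mathbf C^2)^{\otimes3}$, and lies in $D^{\otimes3}\cong M_4(D)$. Its 180 reflections are conjugate to a transposition.

In none of these cases does $V_1/G$ have a projective symplectic resolution. See [Be 1] for (i) and (ii), and [BST] for (iii). In (iv), let $v\in\mathbf C^2$ be general and $0\ne\epsilon\in\wedge^2\mathbf C^2$. The stabilizer of $v\otimes\epsilon$ is $H_3$, so (i) applies.

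There are other groups satisfying (a) and (b), such as the dihedral groups of orders 16, 20 and 24, with $F=\mathbf Q(\sqrt2)$, $\mathbf Q(\sqrt5)$ and $\mathbf Q(\sqrt3)$.

From now on $p>n$ is a prime which is inert in $F$ and does not divide $|G|$. Put $K=W[1/p]$.

**Lemma (1.3).** *There is a supersingular abelian variety $A$ of dimension $2n$ over $k$, with an action of $G$ in which $-1$ is the inversion, such that:*

1. *$H^0(A,\Omega^2_A)^G=k\sigma$ and $H^2(A,\mathcal O_A)^G=k\bar\sigma$, where $\sigma$ and $\bar\sigma\in\wedge^2H^1(A,\mathcal O_A)$ are non-degenerate;*
2. *$H^1(A,\Omega^1_A)^G=H^1(A,\Theta_A)^G=0$;*
3. *$(A,G)$ lifts to a formal abelian scheme $\mathcal A$ over $W$, whose tangent representation over $K$ is a form of $V_1$.*

*If (c) holds, we can also arrange that*

4. *$A^s$ is connected for every reflection $s$, and the group of $G$-coinvariants of $\pi_1(A)$ is zero.*

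*Proof.* Let $E$ be a supersingular elliptic curve. Since $p$ is inert, $\mathrm{End}^0(E)\otimes F\cong D$. Hence $M_n(D)\subset \mathrm{End}^0(E^{2n})$.

The two embeddings $F\to K$ decompose $N=H^1_{\rm cris}(E^{2n})\otimes K$ as $N_1\oplus N_2$, and the Frobenius $\Phi$ interchanges the summands. So $N_i$ is a $2n$-dimensional module over $M_n(D)\otimes_FK$, and is a form of $V_i$.

All slopes of $N$ are $1/2$. Therefore the fixed vectors of $p^{-1}\Phi^2$ give a $G$-stable $\mathbf Q_{p^2}$-structure on $N_2$. Choose a $G$-stable lattice in it, and let $M_2$ be its $W$-span. Put $M_1=\Phi M_2$ and $M=M_1\oplus M_2$. Then
$$\Phi M=p\Phi^{-1}M=M_1\oplus pM_2 ,$$
so $M$ is a Dieudonné lattice. Together with $G$-stable lattices in the $\ell$-adic Tate modules, it defines an abelian variety $A$ isogenous to $E^{2n}$ on which $G$ acts. By the displayed formula,
$$H^0(A,\Omega^1_A)=M_1/pM_1,\qquad H^1(A,\mathcal O_A)=M_2/pM_2 .$$

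Taking $G$-invariants commutes with reduction modulo $p$. This gives the dimensions in (1) and the vanishing of $H^1(\Omega^1_A)^G$.

Let $P\subset M_1/pM_1$ be the smallest subspace with $\sigma\in\wedge^2P$. It lifts to a $G$-stable summand $\tilde P$ of $M_1$, and $\sigma$ lifts to an invariant element of $\wedge^2\tilde P$. By (a) this element is non-degenerate over $K$, so $\tilde P=M_1$. The same argument applies to $\bar\sigma$. This proves (1), and (2) follows because $\sigma$ identifies $\Theta_A$ with $\Omega^1_A$.

The summand $M_1\subset M$ is a $G$-stable lifting of the Hodge filtration. Grothendieck–Messing theory now gives (3).

Assume (c), and let $T$ be the 2-adic Tate module. Let $\rho$ run over the elements of order 3 which are products of two reflections. For each $\rho$ we have $T=T^\rho\oplus(1-\rho)T$, and $1-\rho$ is invertible on the second summand. The $\rho$'s generate a non-trivial normal subgroup, which has no invariants in $V_i$ by (a). So we may replace $T$ by the sublattice $\sum_\rho(1-\rho)T$. After this replacement $T=\sum_\rho(1-\rho)T$, and $T$ has no coinvariants. At odd primes there are none because $-1\in G$.

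The component group of $A^s$ is $H^1(\langle s\rangle,T)$. Choose $\rho=ss'$ of order 3. Since $1-s$ has rank one over $D$, the element $s$ acts trivially on $T^\rho$. On $(1-\rho)T$ it acts semilinearly over the unramified quadratic extension of $\mathbf Z_2$ generated by $\rho$. Both summands have $H^1=0$. Q.E.D.

Let $q:A\to X_0:=A/G$ be the quotient. As a tame quotient by a group of determinant one, $X_0$ is Gorenstein and $F$-rational. Moreover $h^1(\mathcal O_{X_0})=0$ and $h^2(\mathcal O_{X_0})=1$.

A *mirror* is a connected component $C$ of $A^s$, where $s$ is a reflection. Since $2A^s\subset(1+s)A$, each mirror is a translate of the abelian variety $(1+s)A$ by a 2-torsion point. The form $\sigma$ gives a generator $\delta_C$ of the determinant of the normal bundle $\mathcal N_C$. Let $r$ be the number of $G$-orbits of mirrors. In the situation of (1.3)(4), $r=1$.

Let $\Sigma_0\subset X_0$ be the image of the set of points whose stabilizer is neither trivial nor generated by one reflection. Put $U=X_0\setminus\Sigma_0$. At a point of a mirror lying over $U$ we take formal coordinates $x,y,z=(z_1,\dots,z_{2n-2})$ with
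$$s(x,y,z)=(-x,-y,z),\qquad \delta_C=\partial_x\wedge\partial_y .$$
Then $X_0$ is given by $uv=w^2$, where $u=x^2$, $v=y^2$ and $w=xy$.

**Lemma (1.4).** *The locus $\Sigma_0$ has codimension at least 4. In the coordinates above, a first order deformation of $X_0$ over $k[\varepsilon]$ has the form $uv=w^2+\varepsilon a_C$, where $a_C\in k$ depends only on the orbit of $C$. The resulting map $\mathbf T^1_{X_0}\to k^r$ is injective.*

*Proof.* The fixed locus of a subgroup $H$ is smooth and symplectic, so it has even codimension. If the codimension is 2, then $H\subset SL_2(k)$ and all non-trivial elements of $H$ are reflections. By (b), $H$ has order 2. This proves the first assertion.

By depth, $\mathbf T^1_{X_0}=\mathrm{Ext}^1(\Omega^1_{X_0},\mathcal O_{X_0})$ injects into $\mathbf T^1_U$. Also
$$H^1(U,\Theta_U)=H^1(q^{-1}U,\Theta_A)^G=H^1(A,\Theta_A)^G=0 .$$
Hence $\mathbf T^1_{X_0}$ injects into $H^0(U,T^1_U)$.

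The relation $uv-w^2$ spans the kernel $(\det\mathcal N_C^*)^{\otimes2}$ of $S^2(S^2\mathcal N_C^*)\to S^4\mathcal N^*_C$. So $T^1_U$ is a line bundle on $\mathrm{Sing}\,U$, and its pull-back to $C$ is generated by $\delta_C^{\otimes 2}$. A function on the complement of a subset of codimension $\geq2$ in $C$ is constant. Q.E.D.

## 2. Deformation theory

**Proposition (2.1).** *There is a flat formal deformation $\mathfrak X$ of $X_0$ over $R=W[[t_1,\dots,t_r]]$ with the following properties.*

1. *$\mathfrak X$ carries an $R$-linear Poisson bracket which lifts the bivector $\Pi=\sigma^{-1}$.*
2. *At a point of $U$ on the image of the $i$-th orbit of mirrors, $\mathfrak X\otimes_Wk$ is formally given by $uv=w^2-c_i^2/4$. Here $c_i\in k[[t,z]]$ and $c_i\equiv\kappa_it_i \bmod (t_1,\dots,t_r)^2$ for a unit $\kappa_i\in k[[z]]$.*

*Proof.* Consider the sheaf of algebras $\mathcal B_0=q_*\mathcal O_A\rtimes G$ and the idempotent $e=|G|^{-1}\sum g$. We have $e\mathcal B_0e=\mathcal O_{X_0}$.

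The Hochschild cohomology groups of $\mathcal B_0$ over affine open sets form coherent sheaves $\mathcal H^b$ on $X_0$. Since $|G|$ is invertible, $\mathcal H^b$ is the invariant part of $\bigoplus_g\mathcal Ext^b_{A\times A}(\mathcal O_\Delta,\mathcal O_{\Gamma_g})$, where $\Gamma_g$ is the graph of $g$. The Koszul complex gives (cf. [G-K])
$$\mathcal H^b=\Big(\bigoplus_{g\in G}q_*\big(\wedge^{b-d_g}\Theta_{A^g}\otimes\det\mathcal N_{A^g}\big)\Big)^G,\qquad d_g=\mathrm{codim}\,A^g .$$
In particular $\mathcal H^2=\mathcal P\oplus\mathcal T$, where
$$\mathcal P=(q_*\wedge^2\Theta_A)^G,\qquad \mathcal T=\Big(\bigoplus_Cq_*\det\mathcal N_C\Big)^G .$$
The sheaf $\mathcal P$ is the sheaf of alternating biderivations of $\mathcal O_{X_0}$. Let $\delta_i\in H^0(\mathcal T)$ be the sum of the $\delta_C$ over the $i$-th orbit.

**Claim 1.** $H^a(X_0,\mathcal H^b)=0$ *if* $a+b=3$.

*Proof.* Only the identity and the reflections contribute. The central element $-1$ preserves $A$ and each mirror, and acts on them as an inversion. It acts trivially on $\det\mathcal N_C$. So it acts on each relevant cohomology group by $(-1)^{a+b}=-1$, and there are no invariants. Q.E.D.

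Fix a finite affine cover $\{U_i\}$ of $X_0$. Let $S$ be an Artin local $W$-algebra with residue field $k$. A *twisted deformation* of $\mathcal B_0$ over $S$ (cf. [Lo]) consists of flat deformations $\mathcal B_i$ of $\mathcal B_0|_{U_i}$, isomorphisms $\varphi_{ij}:\mathcal B_j\to\mathcal B_i$ on the overlaps, and units $u_{ijl}$. The $\varphi_{ij}$ and $u_{ijl}$ must reduce to the identity over $k$, and satisfy
$$\varphi_{ij}\varphi_{jl}=\mathrm{Ad}(u_{ijl})\varphi_{il},\qquad u_{ijl}u_{ilm}=\varphi_{ij}(u_{jlm})u_{ijm}.$$
On an affine open set, deformations of the sheaf and of its algebra of sections correspond by Ore localization.

**Claim 2.** *Let $S'\to S$ be a surjection whose kernel $I$ is killed by the maximal ideal. Every twisted deformation over $S$ lifts to $S'$. The local algebras of a lifting can be changed by any element of $H^0(\mathcal H^2)\otimes I$.*

*Proof.* We meet four obstructions in turn.

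- The obstructions to lifting the $\mathcal B_i$ agree on overlaps, and give an element of $H^0(\mathcal H^3)\otimes I$.
- Once the $\mathcal B_i$ are lifted, the obstructions to lifting the $\varphi_{ij}$ are sections of $\mathcal H^2\otimes I$. They form a cocycle, because inner automorphisms always lift. If its class vanishes, we can modify the lifted $\mathcal B_i$ so that all $\varphi_{ij}$ lift. We remain free to add a global section of $\mathcal H^2\otimes I$.
- Lift the $\varphi_{ij}$ and the $u_{ijl}$. The failure of the first equation is a derivation. By the second equation over $S$, these derivations form a 2-cocycle modulo inner ones, with a class in $H^2(\mathcal H^1)\otimes I$.
- Once the first equation holds, the failure of the second is a central 3-cocycle, with a class in $H^3(\mathcal H^0)\otimes I$.

All four groups vanish by Claim 1. Q.E.D.

Lift $e$ to idempotents $e_i\in\mathcal B_i$, and call $\Lambda_i=e_i\mathcal B_ie_i$ the *spherical algebras*. They are flat deformations of $\mathcal O_{U_i}$. Any two liftings of $e$ are conjugate by a unit reducing to 1. So the $\varphi_{ij}$ induce isomorphisms $\Lambda_j\cong\Lambda_i$, which are well defined and form a cocycle up to inner automorphisms. If the $\Lambda_i$ are commutative, they therefore glue to a flat deformation of $X_0$.

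Suppose they are commutative over $S$, and take a lifting to $S'$. The commutators in the lifted $\Lambda_i$ are biderivations, and glue to a section of $\mathcal P\otimes I$. Changing the lifting by a section of $\mathcal P\otimes I$ adds that section to the commutator. Changing it by a section of the torsion sheaf $\mathcal T\otimes I$ has no effect on the commutator.

Now let $\mathfrak m$ be the maximal ideal of $R[[\hbar]]$. We construct compatible twisted deformations over the rings $R[[\hbar]]/\mathfrak m^{j}$ whose spherical algebras are commutative modulo $\hbar$. For $j=2$, take the base change of $\mathcal O_{\mathcal A}\rtimes G$ and change it by $\hbar\Pi+\sum t_i\delta_i$. To pass from $j$ to $j+1$, take any lifting. Its commutator modulo $\hbar$ comes from an element of $H^0(\mathcal P)\otimes\mathfrak m^j/\mathfrak m^{j+1}$, which we subtract.

In the limit, the algebras $\Lambda_i/\hbar$ glue to a flat formal deformation $\mathfrak X$ over $R$. The Poisson brackets $\hbar^{-1}[\ ,\ ]\bmod\hbar$ also glue. This proves (1).

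It remains to prove (2). The completion of $\mathcal B_0$ at the given point is a matrix algebra over $B_0=k[[x,y,z]]\rtimes\langle s\rangle$, and $e$ corresponds to $(1+s)/2$. Matrix units lift. So, modulo $p$ and $\hbar$, we obtain a deformation $B$ of $B_0$ over $k[[t]]$ with commutative spherical algebra.

For $c\in(t)\,k[[t,z]]$ let $B_c$ be the deformation of $B_0$ in which $z$ is central and
$$s^2=1,\qquad sx=-xs,\qquad sy=-ys,\qquad xy-yx=cs .$$
It is flat by the Poincaré–Birkhoff–Witt theorem [E-G]. The elements $u=x^2$, $v=y^2$ and $w=(xy+yx)/2$ are central. Together with $z$ they generate the spherical algebra, and
$$uv=(xy)(yx)=(w+cs/2)(w-cs/2)=w^2-c^2/4 .$$
A variation of $c$ represents a generator of the completed stalk $\hat{\mathcal T}\cong k[[z]]$.

Suppose $B\cong B_c$ modulo $(t)^m$. Modulo $(t)^{m+1}$ the two algebras differ by a class in $(\hat{\mathcal P}\oplus\hat{\mathcal T})\otimes(t)^m/(t)^{m+1}$. The first component vanishes, because both spherical algebras are commutative. The second is removed by changing $c$. By induction $B\cong B_c$ for some $c$. The linear term of $c$ is given by $t_i\delta_i$. Q.E.D.

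Let $\mathrm{Def}(X_0)=\mathrm{Spf}\,R_0$ be the base of the semi-universal deformation of $X_0$ over Artin $W$-algebras.

**Proposition (2.2).** *We have $R_0\cong W[[\mu_1,\dots,\mu_r]]$ and $\mathbf T^1_{X_0}\cong k^r$. The map $R_0\to R$ classifying $\mathfrak X$ is finite.*

*Proof.* Put $\bar R=R/\mathfrak m_{R_0}R$. Over $\bar R$ the deformation $\mathfrak X$ is trivial, so its relative singular scheme is flat. At a point as in (2.1)(2), this scheme has the ring $\bar R[[z]]/(c_i^2)$. Flatness forces $c_i^2=0$ in $\bar R[[z]]$.

The elements $c_i|_{z=0}$ generate the maximal ideal of $\bar R$. Hence $\bar R$ is Artinian, and $R$ is finite over $R_0$. It follows that $\dim R_0\ge r+1$. By Lemma (1.4), $R_0$ is a quotient of a power series ring over $W$ in at most $r$ variables. So it is the power series ring in exactly $r$ variables. Q.E.D.

Choose an ample line bundle $L$ on $X_0$ for which the $p$-adic valuation of $L^{2n}$ is minimal. Then $L_A:=q^*L$ is not divisible by $p$ in $NS(A)$. Indeed, if $L_A\equiv pL'$, the norm of $L'$ is an ample bundle on $X_0$ whose pull-back has class $|G|L'$. This contradicts minimality.

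**Proposition (2.3).** *Let $X_\varepsilon$ be a first order deformation of $X_0$ with $a_C=1$ on one orbit of mirrors and $a_C=0$ on the others. Then $L$ does not extend to $X_\varepsilon$.*

*Proof.* **(i)** The de Rham Chern class of $L_A$ is non-zero. Otherwise the polarization $A\to A^\vee$ would vanish on de Rham cohomology, hence on $A[p]$, and $L_A$ would be divisible by $p$.

On the other hand, the Atiyah class of $L_A$ lies in $H^1(A,\Omega^1_A)^G=0$. So $L_A$ has a connection $\nabla$, which we make $G$-invariant by averaging. Its curvature represents the de Rham Chern class. Therefore the curvature is $\lambda\sigma$ with $\lambda\ne0$.

**(ii)** Let $Z\subset A$ be the locus of points with non-trivial stabilizer, and put $A^\circ=A\setminus Z$. Since $q$ is étale on $A^\circ$, the deformation $X_\varepsilon$ induces a deformation $A^\circ_\varepsilon$. Let $\xi=(\xi_{\alpha\beta})$ be a cocycle of vector fields representing it. The operators $1+\varepsilon\nabla_{\xi_{\alpha\beta}}$ define an extension $L^\nabla$ of $L_A$ to $A^\circ_\varepsilon$.

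Suppose that $L$ extends to a line bundle $L_\varepsilon$. The difference of $L^\nabla$ and the pull-back of $L_\varepsilon$ is a class $\eta\in H^1(A^\circ,\mathcal O)$. Consider the exact sequence
$$H^1(A^\circ,\mathcal O)\xrightarrow{\ \partial\ }H^2_Z(A,\mathcal O_A)\longrightarrow H^2(A,\mathcal O_A).$$
We shall compute $\partial\eta$ and show that its image on the right is non-zero.

**(iii)** Since $A$ is smooth and $\mathrm{codim}\,Z\ge2$, a class in $H^2_Z(A,\mathcal O_A)$ is determined by its germs at general points of the mirrors. There the deformation is $uv=w^2+\varepsilon a_C$. We trivialize it by the coordinates $(u,w,z)$ where $x\ne0$, and by $(v,w,z)$ where $y\ne0$. Up to a universal sign this gives
$$\xi=\frac{a_C}{u}\,\frac{\partial}{\partial v}=\frac{a_C}2\Big(\frac1{x^2y}\,\partial_y-\frac1{xy^2}\,\partial_x\Big).$$

Take a local generator of $L_\varepsilon$, and write $\nabla=d+\theta$ with respect to it. Here $\theta=\alpha\,dx+\beta\,dy+\sum\gamma_j\,dz_j$ is regular and $s$-invariant. So $\alpha$ and $\beta$ are odd in $(x,y)$. Locally $\eta$ is the class of $\langle\xi,\theta\rangle$. In local cohomology along $C$, only monomials with negative exponents in both $x$ and $y$ survive. Hence
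$$\langle\xi,\theta\rangle=\frac{a_C}2\Big[\frac{\beta}{x^2y}-\frac{\alpha}{xy^2}\Big]=\frac{a_C}2\,(\partial_x\beta-\partial_y\alpha)\big|_C\,\Big[\frac1{xy}\Big]=\frac{\lambda a_C}2\Big[\frac1{xy}\Big].$$
The class $[1/xy]$ is the image of $\delta_C\in\det\mathcal N_C=\mathcal Ext^2(\mathcal O_C,\mathcal O_A)$. Thus
$$\partial\eta=\pm\frac\lambda2\sum_Ca_C\,\delta_C .$$

**(iv)** Trivialize $\omega_A$ by $\sigma^n$. Then $\delta_C$ trivializes $\omega_C$. By Serre duality, the image of $\delta_C$ in $H^2(A,\mathcal O_A)$ is the functional
$$H^{2n-2}(A,\mathcal O_A)\longrightarrow H^{2n-2}(C,\mathcal O_C)\cong H^{2n-2}(C,\omega_C)=k .$$
We evaluate it on $\bar\sigma^{n-1}$. The space $H^1(C,\mathcal O_C)$ is the $s$-invariant summand of $H^1(A,\mathcal O_A)$, so $\bar\sigma|_C$ is non-degenerate. As $p>n$, the value is non-zero.

The value is the same for all mirrors in an orbit, because $\sigma$ and $\bar\sigma$ are $G$-invariant. The size of the orbit is prime to $p$. So $\partial\eta$ has non-zero image in $H^2(A,\mathcal O_A)$, which contradicts exactness. Q.E.D.

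By a *projective lifting* of $X_0$ we mean a flat projective scheme with closed fibre $X_0$ over the ring of integers of a finite extension of $K$. We regard its geometric generic fibre as a complex variety, through an isomorphism $\mathbf C_p\cong\mathbf C$ which identifies the tangent representation of $\mathcal A$ with $V_1$.

**Theorem (2.4).** *The quotient $X_0=A/G$ has a projective lifting if and only if $G$ contains a reflection. In that case it lifts over $W$, and the geometric generic fibre of any projective lifting is a primitive symplectic variety.*

*Proof.* Suppose $r=0$. Then $R_0=W$, so every formal lifting of $X_0$ is a base change of $\mathcal A/G$. If one of them were projective, the corresponding base change of $\mathcal A$ would be an abelian scheme with an invariant ample line bundle. Its Chern class on the generic fibre would be a non-zero element of $(V_1\otimes V_2)^G$. This contradicts (1.1).

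Suppose $r\ge1$. Since $h^1(\mathcal O_{X_0})=0$, the locus in $\mathrm{Def}(X_0)$ over which $L$ extends is defined by an ideal $J\subset R_0$. The obstruction to extending $L$ over $R_0/\mathfrak m_{R_0}J$ lies in $H^2(\mathcal O_{X_0})\otimes J/\mathfrak m_{R_0}J$. As $h^2(\mathcal O_{X_0})=1$, it follows as in [De] that $J$ is generated by one element $f$.

By Propositions (2.2) and (2.3), the reduction of $f$ modulo $p$ has a non-zero linear term. Hence $R_0/(f)$ is a power series ring over $W$ in $r-1$ variables. Any $W$-point of it gives a projective lifting, by Grothendieck's existence theorem.

Now let $\mathcal X$ be any projective lifting and $X$ its geometric generic fibre. Both are normal and Gorenstein, because $X_0$ is. We use the following theorem of Ma and Schwede ([M-S], see also [FHLR, Lemma 3.5]). Let $\mathcal O$ be an excellent normal local ring of mixed characteristic with a dualizing complex. If its quotient by a non-zero element is $F$-rational, then $\mathcal O$ is pseudo-rational. Every point of $\mathcal X$ specializes into $X_0$, so $X$ has rational singularities.

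Since $R$ is finite over $R_0$, the formal completion of $\mathcal X$ is a pull-back of $\mathfrak X$ after a finite extension of the base. So $\mathcal X$ acquires a Poisson bracket lifting $\Pi$. The $n$-th power of this bivector is a section of the inverse of the relative dualizing sheaf. It vanishes nowhere on $X_0$, hence nowhere on $\mathcal X$. Thus $X$ is symplectic.

By semicontinuity $h^1(\mathcal O_X)=0$ and $h^2(\mathcal O_X)\le1$. A projective variety with canonical singularities satisfies $h^0(\Omega^{[i]})=h^i(\mathcal O)$ [GKP]. So $X$ is primitive. Q.E.D.

## 3. The generic fibre

In this section we also assume (c), and take $A$ as in (1.3)(4). Then $r=1$ and $R=W[[t]]$. Let $\mathcal X$ be a projective lifting over $W$, and $X$ its geometric generic fibre.

**Proposition (3.1).** *$X$ is $\mathbf Q$-factorial and terminal, and $b_2(X)=3$. All flat deformations of $X$ are locally trivial.*

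*Proof.* Semicontinuity, applied to the cotangent complex of $\mathcal X/W$, gives $\dim\mathbf T^1_X\le\dim\mathbf T^1_{X_0}=1$.

Let $Y\to X$ be a $\mathbf Q$-factorial terminalization. By [Na 2], the spaces $\mathrm{Def}(X)$ and $\mathrm{Def}(Y)$ are smooth of the same dimension, and all flat deformations of $Y$ are locally trivial. By [B-L], $H^2(Y)$ is a pure Hodge structure with $h^{2,0}=1$ and $h^{1,1}=h^1(\Theta_Y)$. Therefore $h^{1,1}(Y)\le1$. Since $Y$ is projective, it has $b_2=3$ and Picard number one. Hence $Y=X$. Q.E.D.

**(3.2)** *Comparison of singularities.* Call two excellent local $\mathbf Q$-algebras *equisingular* if they are joined by a chain of regular local homomorphisms, taken in either direction. This relation allows completion, extension of the ground field, and adding or removing a smooth factor.

It preserves regularity. For normal rings it also preserves the *local fundamental group*, by which we mean the étale fundamental group of the regular locus of the strict henselization. This is the local 1-asphericity of regular morphisms in characteristic zero [SGA 4, XV, XIX].

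A symplectic variety is stratified by its iterated singular loci, and is formally the product of a stratum and a transversal slice [Kal]. So all points of a connected stratum, closed or not, are equisingular.

Let $H\subset G$ be a subgroup. By [Na 3], Poisson deformations of $V_1/H$ are unobstructed. The universal one is an algebraic family $\mathcal C_H\to\mathbf A^d$ with a contracting $\mathbf C^*$-action. The number $d$ is the number of conjugacy classes of reflections in $H$, and the fibres are the *Calogero–Moser varieties* of $H$ ([E-G], [G-K], [Be 2]).

For $H=G$ we have $d=1$. The fibres over non-zero points are then isomorphic to a single variety $\mathrm{CM}_G$. By [Na 3, Corollary (5.6)], $\mathrm{CM}_G$ is singular unless $V_1/G$ has a projective symplectic resolution.

**Proposition (3.3).**

1. *Every point of $X$ is equisingular to a point of a Calogero–Moser variety of some subgroup of $G$.*
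2. *Every point of $\mathrm{CM}_G$ is equisingular to a point of $X$.*

*Proof.* Let $\mathfrak X^{\rm rig}\to\Delta$ be the rigid generic fibre of $\mathfrak X$ over $\mathbf C_p$. It is a proper flat Poisson family over the open unit disc. By Proposition (2.2) there are points $t_0,t_1\in\Delta$ whose fibres are $X$ and $\mathcal A^{\rm rig}/G$. We write $\tau$ for a local parameter on $\Delta$ at either point.

**(i)** By GAGA, the infinitesimal neighbourhoods of the fibre over $t_0$ are flat deformations of the scheme $X$. By Proposition (3.1), the completed local ring of $\mathfrak X^{\rm rig}$ at a point $x\in X$ is therefore $\hat{\mathcal O}_{X,x}[[\tau]]$.

**(ii)** Let $x'$ be a point over $t_1$, with stabilizer $H$. The bracket on this fibre comes from an invariant bivector on $\mathcal A$ lifting $\Pi$, which is non-degenerate. By the equivariant formal Darboux theorem, the completion of the fibre at $x'$ is the completion $\hat P$ of the Poisson algebra $P=\mathbf C[V_1]^H$.

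A first order Poisson deformation is a perturbation of finitely many homogeneous relations and brackets, subject to homogeneous linear conditions. So the space of such deformations of $\hat P$ is the product of the graded pieces of the corresponding space for $P$. The latter is finite dimensional, so the two spaces coincide. Since the deformations of $P$ are unobstructed, every formal Poisson deformation of $\hat P$ comes from one of $P$.

Hence there is an arc $\gamma:\mathrm{Spec}\,\mathbf C[[\tau]]\to\mathbf A^d$ through 0 such that $\mathfrak X^{\rm rig}$ at $x'$ and $\gamma^*\mathcal C_H$ at its origin have isomorphic completions over $\mathbf C[[\tau]]$.

**(iii)** Put $\Sigma^0=\mathfrak X^{\rm rig}$ and $\Sigma^{j+1}=\mathrm{Sing}(\Sigma^j_{\rm red})$. These loci are compatible with completion. Let $\mathcal Y$ be an irreducible component of some $\Sigma^j$, in the sense of [Con].

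Localize a completed local ring of $\mathfrak X^{\rm rig}$ at a minimal prime of $\mathcal Y$. Up to equisingularity, the result is independent of the point and of the prime. Indeed, restriction to an affinoid subdomain and completion are regular homomorphisms, and the normalization of $\mathcal Y$ is connected. We call this equisingularity class the *type* of $\mathcal Y$.

Call $\mathcal Y$ *horizontal* if it is not contained in a fibre. By the proper mapping theorem, a horizontal $\mathcal Y$ maps onto $\Delta$. So it meets the fibres over both $t_0$ and $t_1$. By (i), the types of the horizontal components are exactly the equisingularity classes of the points of $X$.

By (ii), each such type is that of a point of the generic fibre of some $\gamma^*\mathcal C_H$. This fibre is defined over a countable field, which can be embedded in $\mathbf C$ over a field of definition of $\mathcal C_H$. This proves (1).

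**(iv)** Take for $x'$ the image of the origin of $\mathcal A$, so that $H=G$ and $d=1$. If $\gamma$ were constant, $\Sigma^1$ would have a horizontal component of codimension 2. Then $X$ would be singular in codimension 2, contrary to Proposition (3.1).

So we may assume $\gamma=\tau^m$. The corresponding algebraic base change of $\mathcal C_G$ has a contracting $\mathbf C^*$-action. Where $\tau\ne0$, it is étale locally the product $\mathrm{CM}_G\times\mathbf C^*$. The closure of each stratum of this open part passes through the origin, and so gives a horizontal component $\mathcal Y$ of the same type. This proves (2). Q.E.D.

**Proposition (3.4).** *If $p$ is large in terms of $G$, then $X_{\rm reg}$ has no non-trivial finite étale cover.*

*Proof.* Let $X'\to X$ be a connected quasi-étale Galois cover with group $\Gamma$.

**Claim 1.** *If $p\nmid|\Gamma|$, then $\Gamma=1$.*

*Proof.* First we show that $\pi_1(U)=1$. By purity, $\pi_1(q^{-1}U)=\pi_1(A)$. So $\pi_1(U)$ is the quotient of $\pi_1(A)\rtimes G$ by the normal subgroup generated by the inertia groups. Each reflection $s\in G$ generates the inertia group of its mirror through the origin, and the reflections generate $G$. Thus $\pi_1(U)$ is a quotient of the coinvariants of $\pi_1(A)$, which vanish by (1.3)(4).

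Replace $W$ by a finite extension over which the cover is defined, and let $\mathcal X'$ be the normalization of $\mathcal X$ in it. By Abhyankar's lemma, after a further extension, $\mathcal X'\to\mathcal X$ is étale at the generic point of $X_0$. By the Zariski–Nagata theorem it is étale over the smooth locus of $\mathcal X$.

The complement of the smooth locus has codimension at least 3 in $\mathcal X$, because $X$ is terminal. Along $U$ the scheme $\mathcal X$ has only hypersurface singularities. Complete intersections of dimension $\ge3$ satisfy purity [SGA 2, X, 3.4]. So the cover is étale over $U$, and its restriction to $U$ has $|\Gamma|$ connected components.

On the other hand, the closed fibre of $\mathcal X'$ is connected. It is a Cartier divisor in an excellent normal scheme, so it stays connected when a closed subset of codimension $\ge2$ is removed [SGA 2, XIII, 2.1]. Hence $\Gamma=1$. Q.E.D.

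**Claim 2.** *If $p>4n+1$, then $1\le\chi(\mathcal O_{X'})\le2^n$.*

*Proof.* Since $X'$ is canonical with trivial canonical class, $b_1(X')\le4n$. A finite subgroup of $GL_{4n}(\mathbf Q)$ has order prime to $p$. So $\Gamma$ acts trivially on $H^1(X',\mathbf Q)$ by Claim 1. Therefore $H^1(X',\mathbf Q)=H^1(X,\mathbf Q)=0$.

This holds for every Galois cover $X'$. The decomposition theorem [H-P] says that $X'$ has a quasi-étale cover which is a product of an abelian variety, Calabi–Yau varieties of dimension $\geq 3$ and irreducible symplectic varieties. The abelian factor is now excluded, and the symplectic form excludes the Calabi–Yau factors.

The reflexive forms on the remaining product have even degree and span a space of dimension at most $2^n$. The same then holds on $X'$. The claim follows from $h^i(\mathcal O_{X'})=h^0(\Omega^{[i]}_{X'})$. Q.E.D.

Calogero–Moser varieties have symplectic singularities, so their local fundamental groups are finite [Br]. The families $\mathcal C_H$ are of finite type and finite in number. Their fibres therefore have only finitely many local topological types. By Proposition (3.3)(1), the orders of the local fundamental groups of $X$ are bounded by a constant $c(G)$ independent of $p$.

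Let $p>\max\{c(G),\,4n+1,\,2^n\}$, and suppose $g\in\Gamma$ has order $p$. If $g$ acted freely, $p$ would divide $\chi(\mathcal O_{X'})$, contrary to Claim 2. So $g$ fixes a point. The stabilizer of this point is a quotient of a local fundamental group of $X$, so its order is less than $p$. This is a contradiction. Hence $p\nmid|\Gamma|$, and Claim 1 applies. Q.E.D.

**Theorem (3.5).** *Let $G$ be one of $G_{22}$, $H_3$, $G_{27}$, $2\cdot J_2$, $H_4$, $G_T$, and let $p\equiv\pm2\pmod5$ be a large prime. Then $A/G$ has a projective lifting over $W$, and its geometric generic fibre $X$ has the following properties.*

1. *$X$ is an irreducible symplectic variety with $\mathbf Q$-factorial terminal singularities and $b_2(X)=3$. Its regular locus has no non-trivial finite étale cover.*
2. *Every point of $\mathrm{CM}_G$ is equisingular to a point of $X$. In particular $X$ is singular.*
3. *$X$ is not deformation equivalent to a $\mathbf Q$-factorial terminalization of $M/\Gamma$, for any compact Kähler symplectic manifold $M$ and any finite group $\Gamma$ of symplectic automorphisms.*

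Deformation equivalence is taken through locally trivial families; compare Proposition (3.1).

*Proof.* The primes in question are inert in $\mathbf Q(\sqrt5)$, so the lifting exists by (1.2) and Theorem (2.4).

By Proposition (3.4) and the decomposition theorem, $X$ is itself a product of irreducible symplectic varieties. It is primitive, so there is only one factor. Together with Proposition (3.1), this proves (1).

Assertion (2) follows from Proposition (3.3)(2), since $\mathrm{CM}_G$ is singular by (1.2) and (3.2).

Suppose that $X$ is deformation equivalent to a terminalization $Y$ of $M/\Gamma$. Then $Y$ is singular, $b_2(Y)=3$, and $Y_{\rm reg}$ has no non-trivial finite étale cover. The symplectic form, its conjugate and an invariant Kähler class show that $b_2(M/\Gamma)\ge3$. So $Y\to M/\Gamma$ has no exceptional divisor. As $M/\Gamma$ has quotient singularities, this means $Y=M/\Gamma$. The map $M\to Y$ is quasi-étale, so $\Gamma=1$ and $Y$ is smooth. This contradiction proves (3). Q.E.D.
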